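\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[T1]{fontenc}
\usepackage{mathrsfs}

\newtheorem{theo}{Theorem}[section]
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}{Claim}

\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{quest}[theo]{Question}
\newtheorem*{prob}{Problem}

\numberwithin{equation}{section}

\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\kb}{\mathfrak{b}}
\newcommand{\kd}{\mathfrak{d}}
\newcommand{\kc}{2^{\aleph_0}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\NA}{\mathscr{NA}}
\newcommand{\MA}{\mathscr{MA}}
\newcommand{\SN}{\mathscr{SN}}
\newcommand{\zfc}{\mathrm{ZFC}}
\newcommand{\rest}{{\upharpoonright}}
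\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title{Meager-additive sets and long iterations of Maharam algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 03E35, 03E17. Secondary: 28A60, 03E40.}

\keywords{Strong measure zero, meager-additivity, Cicho\'n's diagram, Maharam algebra, iterated forcing.}

\begin{abstract}
We show that $\aleph_1<\cov(\sM)<\kb$ is consistent with $\zfc$. In fact, for any regular uncountable $\kappa<\lambda$, it is consistent that every set of fewer than $\kappa$ reals is null-additive, some set of $\kappa$ reals has positive outer measure, and $\kb=\lambda$. The proof rests on a method for iterating Maharam algebras to any length, which keeps the countable chain condition and adds no unbounded reals.
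\end{abstract}

\maketitle

\section{Introduction}

This paper is about the size at which a set of reals can first fail to have strong measure zero.\footnote{Definitions and notation are collected in Section 2.} Borel's conjecture, proved consistent by Laver in \cite{laver}, says that every uncountable set fails. In Laver's model the bounding number $\kb$ is $\aleph_2$, so the first failure occurs below $\kb$. In the opposite direction, Goldstern, Judah, and Shelah \cite{gjs} made all sets of size $\aleph_1$ have strong measure zero without adding unbounded reals. Calder\'on \cite{calderon} did the same for the stronger property of meager-additivity, and thereby answered a question of Bartoszy\'nski and Judah. All three constructions are countable support iterations, and they stop at $\kc=\aleph_2$.

To combine the two phenomena one needs a larger continuum: all sets of size $\aleph_1$ should be meager-additive, while some set of size less than $\kb$ should fail to have strong measure zero. The additivity of the meager ideal is the minimum of $\kb$ and the least size of a set without strong measure zero (see \cite{fremmill}). Hence this is the following question about Cicho\'n's diagram.

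\begin{prob}
Is it consistent that $\aleph_1<\cov(\sM)<\kb$?
\end{prob}

The standard methods do not reach it (see \cite{brendleproblems} for a survey of the difficulties with large continuum). Finite support iterations of uncountable cofinality force $\kb\leq\non(\sM)\leq\cov(\sM)$. Nonseparable measure algebras force $\cov(\sM)=\aleph_1$, and creature constructions such as \cite{fgks} have $\kd=\aleph_1$. The closest result is due to Brendle \cite{shattered}, whose shattered iterations of Cohen and random reals give $\aleph_1<\cov(\sM)<\non(\sM)$. We know of no earlier model in which $\aleph_1<\cov(\sM)<\kb$. A question of Cardona, Mej\'ia, and Rivera-Madrid on meager-additive sets \cite{cmr}, recalled in Section 5, also requires such a model.

We solve the problem, for arbitrary regular values.

\begin{theoalph}\label{mainintro}
Let $\kappa<\lambda$ be regular uncountable cardinals with $\lambda^{<\lambda}=\lambda$. There is a ccc extension in which every set of fewer than $\kappa$ reals is null-additive, and
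\begin{equation*}
\add(\sN)=\cov(\sN)=\cov(\sM)=\non(\sN)=\kappa<\kb=\kc=\lambda.
\end{equation*}
\end{theoalph}

For the proof we first make $\kb$ large, and then run an iteration of length $\kappa$ that adds no unbounded reals. The second step works over any ground model, and we determine the whole of Cicho\'n's diagram after it (Theorem \ref{main}). Neither finite nor countable supports can be used for this step. Instead, we put a single exhaustive submeasure on a long product. If a set $E\subseteq\prod_{t<\delta}X_t$ depends only on the coordinates $\leq t$, then its \emph{$t$-sections} are the subsets of $X_t$ obtained by fixing the coordinates below $t$.

\begin{theoalph}\label{iterintro}
Let $\delta$ be an ordinal. For each $t<\delta$, let $\theta_t$ be an exhaustive submeasure on the clopen subsets of a compact zero-dimensional space $X_t$, with $\theta_t(X_t)=1$. Then there is an exhaustive submeasure $\nu$ on the clopen subsets of $T=\prod_{t<\delta}X_t$, with $\nu(T)>0$, such that the following hold for every $\eps>0$.
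\begin{enumerate}
\item\label{B1} If a clopen set $E$ depends only on the coordinates $\leq t$, and $\theta_t(A)\leq\eps$ for all $t$-sections $A$ of $E$, then $\nu(E)\leq16\eps$.
\item\label{B2} There is an integer $N=N(\eps)$ with the following property. If $t_1<\dots<t_N$, the clopen set $E_i$ depends only on the coordinates $\leq t_i$, and $\theta_{t_i}(A)\geq\eps$ for all $t_i$-sections $A$ of $E_i$, then $\nu(T\setminus(E_1\cup\dots\cup E_N))\leq\eps$.
\end{enumerate}
\end{theoalph}

The completion of $\nu$ is a Maharam algebra, so it is ccc and $\omega^\omega$-bounding. The two clauses act as conditional Borel--Cantelli lemmas. The first makes each coordinate avoid the small sets coded by earlier coordinates, and the second makes the coordinates meet large sets often.

Theorem \ref{iterintro} builds on Talagrand's solution of Maharam's problem \cite{talagrand}, which in turn uses ideas of Roberts \cite{roberts} and Farah \cite{farah}. We take from there the hierarchy of thin sets, the form of their weights, and the passage to a limit along an ultrafilter. Talagrand works with $\omega$ many finite factors, and his proof of exhaustivity uses that every initial segment of the product is finite. Our new ingredient is that a thin set is paid for only at those points whose past calls for it. This gives a Fubini inequality, which replaces the finiteness of the past. It also requires a new proof that the submeasure is not zero.

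Section 2 collects the known facts that we use. In Section 3 we construct the submeasures and prove Theorem \ref{iterintro}. In Section 4 we force with them and prove Theorem \ref{mainintro}. Section 5 contains some remarks and questions.

\section{Preliminaries}

\subsection{Terminology}

We write $\bN$ for the set of non-negative integers, and $\bC$ for the Cantor group with its usual measure. The ideals of null and meager subsets of $\bC$ are $\sN$ and $\sM$. The cardinals $\kb$ and $\kd$ are the least sizes of an unbounded family and of a dominating family in $\bN^\bN$, ordered by eventual domination. For the other invariants we follow \cite{bj}.

A \emph{slalom} is a sequence $S$ of subsets of $\bN$ with $|S(n)|\leq n$. It \emph{captures} $x\in\bN^\bN$ if $x(n)\in S(n)$ for all but finitely many $n$.

\subsection{Small sets and Cicho\'n's diagram}

A set $X\subseteq\bC$ has \emph{strong measure zero} if for every sequence $(\eps_n)$ of positive reals it can be covered by sets $U_n$ of diameter at most $\eps_n$. It is \emph{meager-additive} if $X+M\in\sM$ for all $M\in\sM$, and \emph{null-additive} if $X+M\in\sN$ for all $M\in\sN$. We denote these classes by $\SN$, $\MA$, and $\NA$. By theorems of Shelah \cite{shelah} and of Galvin, Mycielski, and Solovay (see \cite[Chapter 8]{bj}),
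\begin{equation*}
\NA\subseteq\MA\subseteq\SN\subseteq\sN.
\end{equation*}

We will use the inequalities of Cicho\'n's diagram freely, along with the following characterizations. The first is due to Shelah \cite{shelah}. The others are due to Bartoszy\'nski and Miller; see \cite[Sections 2.3 and 2.4]{bj} and \cite[Section 5]{blass}.

\begin{prop}\label{chars}\leavevmode
\begin{enumerate}
\item\label{charNA} A set $X\subseteq\bC$ is null-additive if, and only if, for every partition of $\bN$ into finite intervals $(I_n)$ there are sets $S_n\subseteq2^{I_n}$ with $|S_n|\leq n$ such that each $x\in X$ satisfies $x\rest I_n\in S_n$ for all but finitely many $n$.
\item\label{charN} $\add(\sN)$ is the least size of a subset of $\bN^\bN$ whose members are not all captured by one slalom. $\cof(\sN)$ is the least size of a family of slaloms such that every element of $\bN^\bN$ is captured by one of them.
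\item\label{charM} $\cov(\sM)$ is the least size of a set $F\subseteq\bN^\bN$ such that no function is infinitely often equal to every member of $F$. $\non(\sM)$ is the least size of a set $F\subseteq\bN^\bN$ such that every function is infinitely often equal to some member of $F$.\qed
\end{enumerate}
\end{prop}

\subsection{Submeasures and forcing}

A \emph{submeasure} on a Boolean algebra is a monotone, subadditive function $\nu$ into $[0,\infty)$ with $\nu(0)=0$. It is \emph{exhaustive} if $\nu(E_n)\to0$ for every disjoint sequence $(E_n)$. Equivalently, for every increasing sequence $(U_n)$ and every $\eps>0$ there is an $n$ such that $\nu(U_m\setminus U_n)\leq\eps$ for all $m$.

A \emph{Maharam algebra} is a complete Boolean algebra with a strictly positive submeasure that is \emph{continuous}, meaning that $\nu(b_n)\to0$ whenever $(b_n)$ decreases to $0$. The next proposition is standard; see \cite[\S393]{fremlin}.

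\begin{prop}\label{completion}
Let $\nu$ be a non-zero exhaustive submeasure on a Boolean algebra. The metric completion of the algebra under the pseudometric $\nu(E\mathbin{\triangle}F)$ is a Maharam algebra, as witnessed by the extension of $\nu$. Every Maharam algebra is ccc and weakly distributive, and so it is $\omega^\omega$-bounding as a forcing notion.\qed
\end{prop}

\begin{lem}[Folklore]\label{limsup}
Let $\nu$ be an exhaustive submeasure on an algebra of clopen subsets of a compact space. If $\nu(Z_i)>\eps>0$ for all $i\in\bN$, then some point belongs to infinitely many $Z_i$.
\end{lem}

\begin{proof}
By exhaustivity, choose $m_j\geq j$ such that the set $K_j:=Z_j\cup\dots\cup Z_{m_j}$ satisfies $\nu(Z_m\setminus K_j)\leq\eps2^{-j-1}$ for all $m\geq j$. Then $\nu(K_0\cap\dots\cap K_m)\geq\nu(Z_m)-\eps>0$ for every $m$. By compactness, some point belongs to all the $K_j$.
\end{proof}

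\section{The submeasures $\nu_k$}

Throughout this section, fix $\delta$, $X_t$, and $\theta_t$ as in Theorem \ref{iterintro}. We think of $t$ as time.

A \emph{cut} is an ordinal $s\leq\delta$. Let $T^s:=\prod_{s\leq t<\delta}X_t$, so that $T=T^0$. If $z\in T^s$ and $r\geq s$, then $z\rest r$ is the restriction of $z$ to $[s,r)$. A set $E\subseteq T^s$ is \emph{decided at $r$} if membership of $z$ in $E$ depends only on $z\rest r$. For any $E\subseteq T^s$, we write
\begin{equation*}
E[z,r]:=\{y\in T^r:(z\rest r)^\frown y\in E\}.
\end{equation*}
A clopen set $E$ is a finite union of clopen boxes. So for each $r$ there is a finite partition of $T^s$ into clopen sets decided at $r$, on each of which $z\mapsto E[z,r]$ is constant.

For integers $j,n\geq1$, put
\begin{equation*}
\alpha_j:=4^{-j-2},\qquad w_j(n):=\max\{2^{-j},32n^{-\alpha_j}\},\qquad c_j:=16(1-2^{-j}).
\end{equation*}
Note that $8\leq c_j<16$, and that
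\begin{gather}
w_j(q)\leq M^{\alpha_j}w_j(n)\quad\text{whenever }M\geq1\text{ and }q\geq n/M,\label{shorten}\\
w_j(n)<16\quad\text{implies}\quad n>2^{1/\alpha_j}\geq2^{4j+17}.\label{long}
\end{gather}

\subsection{Bets and portfolios}

Fix an integer $p\geq1$ until Section \ref{limit}. We define functions $\varphi_k^s$ on the clopen subsets of $T^s$, for all cuts $s$ at once, by downward recursion on $k=p,p-1,\dots,1$.

\begin{defin}\label{bets}
There are two kinds of \emph{bets} on $T^s$.
\begin{enumerate}
\item A \emph{simple bet} consists of a time $t\in[s,\delta)$, a clopen set $A\subseteq X_t$, and a clopen set $B\subseteq T^s$ decided at $t$. It \emph{starts} at $t$, and its \emph{price} is $16\theta_t(A)$. It \emph{catches} $z$ if $z\in B$ and $z(t)\in A$.
\item For $1\leq j<p$, a \emph{bet of level $j$} consists of cuts $s\leq s_0<\dots<s_n$, with $n\geq1$, and clopen sets $B,H_1,\dots,H_n\subseteq T^s$. We require that $B$ is decided at $s_0$, that $H_i$ is decided at $s_i$, and that
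\begin{equation*}
\varphi_{j+1}^{s_{i-1}}(H_i[z,s_{i-1}])>2^{-j}\quad\text{for all }z\in T^s\text{ and }1\leq i\leq n.
\end{equation*}
The bet \emph{starts} at $s_0$, and its \emph{price} is $w_j(n)$. Its \emph{windows} are the intervals $[s_{i-1},s_i)$, and $z$ \emph{clears} the $i$th window if $z\in H_i$. The bet \emph{catches} $z$ if $z\in B$ and $z$ clears none of its windows.
\end{enumerate}
In both cases the bet is \emph{active} at $z$ if $z\in B$.

A \emph{$k$-portfolio} is a finite family of bets, each of them simple or of a level $j$ with $k\leq j<p$. Its \emph{cost} at $z$ is the total price of its bets that are active at $z$, and its \emph{norm} is its maximal cost. It \emph{covers} $E$ if every point of $E$ is caught by one of its bets. We let
\begin{equation*}
\varphi_k^s(E):=\inf\big(\{16\}\cup\{\text{norms of $k$-portfolios on $T^s$ that cover $E$}\}\big).
\end{equation*}
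\end{defin}

Thus a bet may be placed or not according to the past, but the positions of its windows do not change once it is placed. The union of two portfolios is a portfolio, so each $\varphi_k^s$ is a submeasure. Clearly $\varphi_k^s\leq\varphi_{k+1}^s$.

Two operations will be used repeatedly. A portfolio on $T^r$ can be regarded as a portfolio on $T^s$ for any $s\leq r$. Conversely, suppose that all bets of a portfolio on $T^s$ start at or after $r$, and let $u\in\prod_{s\leq t<r}X_t$. Taking sections at $u$ gives a portfolio on $T^r$. The new portfolio catches $y$ exactly when the old one catches $u^\frown y$, and the two costs agree.

The first operation gives the Fubini inequality.

\begin{lem}\label{fubini}
Let $E\subseteq T$ be clopen, and let $R$ be a finite set of cuts. If for every $z\in E$ there is an $r\in R$ with $\varphi_k^r(E[z,r])<\eps$, then $\varphi_k^0(E)<\eps$.
\end{lem}

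\begin{proof}
We may assume that $\eps\leq16$. For $r\in R$, consider the set of $z\in T$ for which $r$ is the least member of $R$ with $\varphi_k^r(E[z,r])<\eps$. This set is clopen and decided at $r$. Split it into finitely many clopen pieces $D$, decided at $r$, on which $E[z,r]$ is constant. For each piece, choose a $k$-portfolio on $T^r$ of norm less than $\eps$ that covers this section. Regard it as a portfolio on $T$, and replace the set $B$ of each of its bets by $B\cap D$. The pieces, for all $r\in R$, are pairwise disjoint. So the union of these portfolios has norm less than $\eps$, and it covers $E$.
\end{proof}

\subsection{Escaping from a portfolio}

The next theorem is the heart of the construction. We build a point in boundedly many phases. In each phase, the bets of higher level are handled by the inductive hypothesis, applied to short pieces of them.

\begin{theo}\label{escape}
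For all $k\leq p$ and all cuts $s$, we have $\varphi_k^s(T^s)\geq c_k$.
\end{theo}

\begin{proof}
We use downward induction on $k$. Let $\Pi$ be a $k$-portfolio on $T^s$ of norm less than $c_k$. We must find a point that $\Pi$ does not catch. We discard the bets that are nowhere active, so that all prices are less than $16$.

If $k=p$, all bets are simple, and we choose $z(t)$ by recursion on $t$. Given $z\rest t$, the active bets that start at $t$ have total price less than $16=16\theta_t(X_t)$. So their sets $A$ do not cover $X_t$, and we take $z(t)$ outside all of them.

Now let $k<p$, and put
\begin{equation*}
\eps:=2^{-k},\qquad W:=2^{k+5},\qquad P:=2^{2k+8},\qquad M:=2P.
\end{equation*}
Call the bets of level $k$ \emph{low}, and all other bets of $\Pi$ \emph{high}. For a bet $a$ with $n$ windows, let $q(a):=\lceil n/M\rceil$. The \emph{weight} of $a$ is its price if $a$ is simple, $w_j(q(a))$ if $a$ has level $j>k$, and $1$ if $a$ is low.

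If $j>k$, then $(2k+9)\alpha_j\leq2^{-k-1}$, and so
\begin{equation*}
M^{\alpha_j}\leq1+2^{-k-1}\leq c_{k+1}/c_k.
\end{equation*}
By \eqref{shorten}, the high bets that are active at any given point have total weight less than $c_{k+1}$. Fewer than $2^{k+4}$ low bets are active at any point, since each has price at least $2^{-k}$. Therefore:
\begin{equation}\label{total}
\text{at every point, the active bets have total weight less than }W.
\end{equation}

A bet $a$ is \emph{heavy} in an interval $J$ if either $a$ is simple and starts in $J$, or at least $q(a)$ windows of $a$ are contained in $J$. Observe that
\begin{equation}\label{few}
\text{no bet is heavy in more than $M$ pairwise disjoint intervals.}
\end{equation}

Let $a$ be a high bet that is heavy in $[r,\delta)$. We define a bet $a^r$ as follows. If $a$ is simple, then $a^r:=a$. Otherwise $a^r$ has the same level and the same set $B$ as $a$, and consists of the first $q(a)$ windows of $a$ contained in $[r,\delta)$, with their sets $H_i$. In both cases $a^r$ starts at or after $r$, its price is the weight of $a$, and it catches every point that $a$ catches.

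Say that $[r,r')$ is \emph{safe} for $z$ if there is no high bet $a$, heavy in $[r,r')$, such that $a^r$ catches $z$. This depends only on $z\rest r'$.

\begin{claim}\label{survive}
Every $u\in\prod_{s\leq t<r}X_t$ extends to a point $z\in T^s$ for which all the intervals $[r,r')$ are safe.
\end{claim}

\begin{proof}[Proof of Claim \ref{survive}]
The sections at $u$ of all the bets $a^r$ form a $(k+1)$-portfolio on $T^r$ of norm less than $c_{k+1}$. Apply the inductive hypothesis.
\end{proof}

Let $[r,e)$ be a window of a low bet. Call it \emph{quiet} for $z$ if the bets that are active at $z$, start at or before $r$, and are heavy in $[r,e)$ have total weight at most $\eps/2$. This depends only on $z\rest r$. For a point $z$, define the \emph{exit time} from the window as follows. It is the least cut $r'$ with $r<r'<e$ such that the bets that are active at $z$ and start in $(r,r']$ have total weight greater than $\eps/2$. If there is no such cut, the exit time is $e$.

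\begin{claim}\label{attempt}
Let $[r,e)$ be a window of a low bet, with associated set $H$, and suppose that it is quiet for $u\in\prod_{s\leq t<r}X_t$. Then $u$ extends to a point $z\in H$, with exit time $r'$, such that $[r,r')$ is safe for $z$, and no low bet that is active at $z$ is heavy in $[r,r')$.
\end{claim}

\begin{proof}[Proof of Claim \ref{attempt}]
Form a portfolio from two groups of bets. The first group consists of the bets $a^r$, where $a$ is high, starts at or before $r$, is active at $u$, and is heavy in $[r,e)$. Its total price is at most $\eps/2$, because the window is quiet.

The second group contains one bet for each high bet $a$ that starts at some $\sigma>r$. It is $a^r$, with its set $B$ replaced by
\begin{equation*}
\{z\in B:\text{the bets of $\Pi$ active at $z$ and starting in $(r,\sigma]$ have total weight}\leq\eps/2\}.
\end{equation*}
This set is clopen and decided at $\sigma$. The second group costs at most $\eps/2$ at every point. To see this, consider the largest $\sigma$ at which a bet of the group that is active at the point starts.

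Taking sections at $u$, we obtain a $(k+1)$-portfolio on $T^r$ of norm at most $\eps$. By Definition \ref{bets}, the section of $H$ at $u$ has $\varphi_{k+1}^r$-value greater than $\eps$. So some $z\in H$ that extends $u$ is not caught by either group. Let $r'$ be its exit time.

Suppose that $a\in\Pi$ is active at $z$ and heavy in $[r,r')$. If $a$ starts at or before $r$, then it is one of the bets counted in the definition of quietness. If $a$ starts at $\sigma>r$, then $\sigma<r'$, so the active bets starting in $(r,\sigma]$ have total weight at most $\eps/2$. In both cases the weight of $a$ is at most $\eps/2$, and so $a$ is not low. Moreover, in the first case $a^r$ belongs to the first group, and in the second case its modified copy is active at $z$. Hence $a^r$ does not catch $z$.
\end{proof}

We now build the required point, alternating between two kinds of phases. We begin with a waiting phase at $r=s$, with $u$ empty.

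\emph{Waiting.} Given $u$ defined on $[s,r)$, take $z$ as in Claim \ref{survive}. Look for the least cut $r'\geq r$ at which a quiet window of some low bet begins, where this bet is active at $z$, and $z$ has cleared none of its earlier windows. If there is no such cut, the phase is $[r,\delta)$, and $z$ is our final point. Otherwise the phase is $[r,r')$, which may be empty. We keep $z\rest r'$, and make an attempt on such a window.

\emph{Attempt.} Given $u$ defined on $[s,r)$ and the chosen window $[r,e)$, take $z$ and $r'$ as in Claim \ref{attempt}. The phase is $[r,r')$. We keep $z\rest r'$, and start a waiting phase at $r'$. The attempt \emph{succeeds} if $r'=e$, and it \emph{fails} otherwise.

Attempts begin at strictly increasing cuts that occur in $\Pi$, so the process ends with a point $z\in T^s$. What we know about a phase $[r,r')$ depends only on the coordinates below $r'$, so it remains true for this final point. In particular, the phases partition $[s,\delta)$, and each of them is safe for $z$.

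Let us count the phases. A successful attempt clears a window of an active low bet, and that bet is never chosen again. So there are fewer than $2^{k+4}$ successes. For a failed attempt $[r,r')$, the active bets starting in $(r,r']$ have total weight greater than $\eps/2$. These intervals are pairwise disjoint, so by \eqref{total} there are fewer than $2W/\eps=2^{2k+6}$ failures. Hence there are fewer than $2^{2k+7}$ attempts, and at most $P$ phases.

Suppose now that some $a\in\Pi$ catches $z$. Since all phases are safe, $a$ is not simple. Let $n$ be its number of windows. Fewer than $P$ of these windows fail to be contained in a single phase. A phase in which $a$ is not heavy contains fewer than $n/M$ of them, so all such phases together contain at most $Pn/M=n/2$.

If $a$ is high, then by safety it is heavy in no phase. Thus $n<P+n/2$, which contradicts \eqref{long}.

If $a$ is low, then by Claim \ref{attempt} it is heavy in no attempt. A window of $a$ that is contained in a waiting phase is not quiet, for otherwise that phase would have ended no later than the beginning of the window. By \eqref{total} and \eqref{few}, fewer than $2MW/\eps=2^{4k+15}$ windows of $a$ are not quiet for $z$. Therefore $n<P+n/2+2^{4k+15}$. This gives $n<2^{4k+17}$, which again contradicts \eqref{long}.
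\end{proof}

\begin{lem}\label{cylinder}
If $t<\delta$ and $A\subseteq X_t$ is clopen, then
\begin{equation*}
\varphi_k^t(\{y\in T^t:y(t)\in A\})\geq\min\{16\theta_t(A),4\}.
\end{equation*}
\end{lem}

\begin{proof}
Let $\Pi$ be a $k$-portfolio on $T^t$ whose norm is less than the right-hand side, and discard its nowhere active bets. The simple bets that start at $t$ are then active everywhere, and their total price is less than $16\theta_t(A)$. So some $x\in A$ avoids all their sets.

Remove these simple bets, and delete the first window of every other bet that starts at $t$. By \eqref{long} and \eqref{shorten}, some windows remain, and the prices at most double. Taking sections at $x$, we obtain a $k$-portfolio on $T^{t+1}$ of norm less than $8$. By Theorem \ref{escape}, it does not catch some point $y$. Then $\Pi$ does not catch $x^\frown y$.
\end{proof}

\subsection{Exhaustivity}\label{limit}

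We now let $p$ vary, and write $\varphi_{k,p}^s$ for the submeasures above. Fix a non-principal ultrafilter on $\bN$. For all $k\geq1$ and all cuts $s$, let $\nu_k^s(E)$ be the limit of $(\varphi_{k,p}^s(E):p\geq k)$ along this ultrafilter. We abbreviate $\nu_k^0$ to $\nu_k$. Let $N_k$ be the least integer such that $w_k(N_k)=2^{-k}$.

\begin{prop}\label{props}
Each $\nu_k^s$ is a submeasure, and the following hold for clopen sets.
\begin{enumerate}
\item\label{pa} $\nu_k^s(T^s)\geq8$, and $\nu_k^s\leq\nu_{k+1}^s$.
\item\label{pb} If $E\subseteq T$ is decided at $t+1$, and $\theta_t(A)\leq\eps$ for all $t$-sections $A$ of $E$, then $\nu_k(E)\leq16\eps$.
\item\label{pc} $\nu_k^t(\{y\in T^t:y(t)\in A\})\geq\min\{16\theta_t(A),4\}$.
\item\label{pd} Let $R$ be a finite set of cuts. If for every $z\in E\subseteq T$ there is an $r\in R$ with $\nu_k^r(E[z,r])\leq\eps$, then $\nu_k(E)\leq\eps$.
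\item\label{pe} Let $s_0<\dots<s_{N_k}$ be cuts. Suppose that $H_i\subseteq T$ is decided at $s_i$, and that $\nu_{k+1}^{s_{i-1}}(H_i[z,s_{i-1}])>2^{-k}$ for all $z$ and $1\leq i\leq N_k$. Then $\nu_k(T\setminus\bigcup_iH_i)\leq2^{-k}$.
\end{enumerate}
\end{prop}

\begin{proof}
Items \eqref{pa} and \eqref{pc} come from Theorem \ref{escape} and Lemma \ref{cylinder}. For \eqref{pb}, use one simple bet for each $t$-section $A$ of $E$, active exactly where the section is $A$.

In \eqref{pd} and \eqref{pe} only finitely many sections occur. So any strict inequalities that they satisfy in the limit hold simultaneously for a set of $p$ in the ultrafilter. Now \eqref{pd} follows from Lemma \ref{fubini}, applied to every $\eps'>\eps$. In \eqref{pe}, for such $p>k$ the sets $H_i$, together with $B=T$, form a bet of level $k$ and price $2^{-k}$.
\end{proof}

For a cut $\gamma$, let $\sA_\gamma$ be the algebra of clopen subsets of $T$ that are decided at $\gamma$.

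\begin{theo}\label{exhaustive}
For every $\gamma\leq\delta$, all the submeasures $\nu_k$ are exhaustive on $\sA_\gamma$.
\end{theo}

\begin{proof}
We use induction on $\gamma$. The case $\gamma=0$ is trivial.

Let $\gamma=t+1$. Suppose that the sets $E_i\in\sA_\gamma$ are pairwise disjoint, and that $\nu_k(E_i)>2\eps>0$ for all $i\in\bN$. Let $Z_i\in\sA_t$ be the set of all $z$ such that the $t$-section of $E_i$ at $z\rest t$ has $\theta_t$-value greater than $\eps/16$. By Proposition \ref{props}\eqref{pb} we have $\nu_k(E_i\setminus Z_i)\leq\eps$, and so $\nu_k(Z_i)>\eps$. By the inductive hypothesis and Lemma \ref{limsup}, some $z$ belongs to infinitely many $Z_i$. The corresponding $t$-sections are pairwise disjoint, which contradicts the exhaustivity of $\theta_t$.

Let $\gamma$ be a limit ordinal. Then every member of $\sA_\gamma$ is decided at some cut below $\gamma$. Fix $k$, let $N:=N_k$, and let $(U_n)$ be an increasing sequence in $\sA_\gamma$. We will find an $n$ such that
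\begin{equation}\label{cauchy}
\nu_k(U_m\setminus U_n)\leq3\cdot2^{-k}\quad\text{for all }m.
\end{equation}
We choose cuts $0=s_0<\dots<s_N<\gamma$ and integers $n_1,\dots,n_N$ by recursion. Given $s_{i-1}$, the sets
\begin{equation*}
L_{i,n}:=\{z\in T:\nu_{k+1}^{s_{i-1}}(U_n[z,s_{i-1}])>2^{-k}\}
\end{equation*}
belong to $\sA_{s_{i-1}}$, and they increase with $n$. By the inductive hypothesis, there is an $n_i$ such that
\begin{equation}\label{error}
\nu_k(L_{i,m}\setminus L_{i,n_i})\leq2^{-k}/N\quad\text{for all }m.
\end{equation}
Choose $s_i$ with $s_{i-1}<s_i<\gamma$ such that $U_{n_i}$ is decided at $s_i$, and put
\begin{equation*}
H_i:=U_{n_i}\cup(T\setminus L_{i,n_i}).
\end{equation*}
If $z\in L_{i,n_i}$, then $H_i[z,s_{i-1}]=U_{n_i}[z,s_{i-1}]$. Otherwise $H_i[z,s_{i-1}]$ is the whole space. So the sets $H_i$ satisfy the hypothesis of Proposition \ref{props}\eqref{pe}.

Let $n:=\max_in_i$, and fix $m$. A point of $U_m\setminus U_n$ that belongs to $H_i$ must lie outside $L_{i,n_i}$. Hence
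\begin{equation*}
U_m\setminus U_n\subseteq\Big(T\setminus\bigcup_iH_i\Big)\cup\bigcup_i(L_{i,m}\setminus L_{i,n_i})\cup\bigcup_i(U_m\setminus L_{i,m}).
\end{equation*}
Each of the three sets on the right has $\nu_k$-value at most $2^{-k}$. For the first this is Proposition \ref{props}\eqref{pe}, and for the second it is \eqref{error}. For the third, apply Proposition \ref{props}\eqref{pd} with $R=\{s_0,\dots,s_{N-1}\}$, using that $\nu_k^r\leq\nu_{k+1}^r$. This proves \eqref{cauchy}.

Finally, $\nu_k\leq\nu_l$ for all $l\geq k$. Applying \eqref{cauchy} to arbitrarily large $l$, we see that $\nu_k$ is exhaustive on $\sA_\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iterintro}]
Let $\nu:=\nu_1$. It is exhaustive by Theorem \ref{exhaustive}. Proposition \ref{props} gives $\nu(T)\geq8$ and clause \eqref{B1}.

For clause \eqref{B2}, choose $k\geq1$ with $2^{-k}\leq\eps$, and let $N(\eps):=N_k$. Given $t_i$ and $E_i$, put $s_{i-1}:=t_i$ for $1\leq i\leq N_k$, and $s_{N_k}:=t_{N_k}+1$. Then $E_i$ is decided at $s_i$. By Proposition \ref{props}\eqref{pc},
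\begin{equation*}
\nu_{k+1}^{s_{i-1}}(E_i[z,s_{i-1}])\geq\min\{16\eps,4\}>2^{-k}\quad\text{for all }z.
\end{equation*}
Now apply Proposition \ref{props}\eqref{pe}, and recall that $\nu\leq\nu_k$.
\end{proof}

\section{A proof of the main result}

We prove a more precise statement, which applies to every ground model.

\begin{theo}\label{main}
Let $\kappa$ be a regular uncountable cardinal. There is a Maharam algebra $\bB$ of size at most $\kappa^{\aleph_0}$ that preserves the values of $\kb$ and $\kd$, and forces the following.
\begin{enumerate}
\item\label{m1} $\non(\mathscr{I})=\cov(\mathscr{I})=\kappa$ for each of the ideals $\mathscr{I}=\NA,\MA,\SN,\sN$.
\item\label{m2} $\add(\sN)=\add(\sM)=\min\{\kb,\kappa\}$, and $\cof(\sM)=\cof(\sN)=\max\{\kd,\kappa\}$.
\item\label{m3} $\cov(\sM)=\min\{\kd,\kappa\}$, and $\non(\sM)=\max\{\kb,\kappa\}$.
\end{enumerate}
\end{theo}

Theorem \ref{mainintro} is a special case, as we check first.

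\begin{proof}[Proof of Theorem \ref{mainintro}]
Force Martin's Axiom together with $\kc=\lambda$ by the usual ccc iteration. Then $\kb=\kd=\lambda$. Now force with the algebra $\bB$ that Theorem \ref{main} gives for $\kappa$. The continuum remains $\lambda$, since $\bB$ is ccc and has size at most $\lambda$. The other values are given by Theorem \ref{main}.
\end{proof}

We define $\bB$ as follows. Apply Theorem \ref{iterintro} with $\delta=\kappa$ and the following factors, where $\alpha<\kappa$ is zero or a limit ordinal.
\begin{itemize}
\item $X_\alpha:=\bC$, and $\theta_\alpha$ is the usual measure.
\item For $n\geq1$, $X_{\alpha+n}:=\{0,\dots,n\}$, and $\theta_{\alpha+n}(A):=1$ for every non-empty $A$.
\end{itemize}
Let $\bB$ be the Maharam algebra obtained from $\nu$ by Proposition \ref{completion}. It is the completion of a space of size at most $\kappa$, so $|\bB|\leq\kappa^{\aleph_0}$. Let $\bB_\alpha$ be the metric closure of $\sA_\alpha$ in $\bB$. By continuity of $\nu$, it is closed under countable suprema, and so by the ccc it is a complete subalgebra.

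Let $G$ be a $V$-generic filter on $\bB$, and put $V_\alpha:=V[G\cap\bB_\alpha]$. The filter determines a point $z$ of the product, which belongs to a ground model clopen set exactly when the class of that set is in $G$. Every element of $\bB$ is the limit of a sequence of clopen sets, and $\kappa$ is regular and uncountable. Hence every real of $V[G]$ belongs to some $V_\alpha$, and every set of fewer than $\kappa$ reals is included in some $V_\alpha$. From now on, $\alpha$ ranges over the limit ordinals below $\kappa$.

We will use two consequences of the continuity of $\nu$. The first is the Borel--Cantelli lemma: if $(b_k)\in V$ and $\sum_k\nu(b_k)<\infty$, then only finitely many $b_k$ belong to $G$. The second is an approximation property.

\begin{lem}\label{approx}
Let $\tau$ be a $\bB_\alpha$-name for an element of a countable set $D\in V$, and let $\eta>0$. There is a function $g\colon T\to D$ with finitely many values, and with fibers in $\sA_\alpha$, such that the Boolean value of ``$\tau\neq g(z)$'' has submeasure less than $\eta$.
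\end{lem}

\begin{proof}
Choose $d_1,\dots,d_m\in D$ such that the Boolean values $b_i$ of ``$\tau=d_i$'' have a join whose complement has submeasure less than $\eta/2$. Choose $E_i\in\sA_\alpha$ within distance $\eta/2m$ of $b_i$. Let $g(y):=d_i$ for the least $i$ with $y\in E_i$, and $g(y):=d_1$ if there is no such $i$. The Boolean value of ``$\tau\neq g(z)$'' lies below the join of that complement and the $m$ symmetric differences.
\end{proof}

\begin{lem}\label{random}
The real $z(\alpha)$ is random over $V_\alpha$.
\end{lem}

\begin{proof}
Every null Borel set coded in $V_\alpha$ is included in $\bigcap_m\bigcup_{k\geq m}C_k$ for some sequence $(C_k)\in V_\alpha$ of clopen sets, where $C_k$ has measure at most $2^{-k}$. Fix a $\bB_\alpha$-name for such a sequence. Apply Lemma \ref{approx} to $C_k$, with $\eta=2^{-k}$, to obtain a function $g_k$ whose values are clopen sets of measure at most $2^{-k}$. By Theorem \ref{iterintro}\eqref{B1},
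\begin{equation*}
\nu(\{y\in T:y(\alpha)\in g_k(y)\})\leq16\cdot2^{-k}.
\end{equation*}
So the Boolean value of ``$z(\alpha)\in C_k$'' has submeasure at most $17\cdot2^{-k}$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{lem}\label{slalom}
For every $\alpha$, and every $f\in\bN^\bN\cap V$, there is a slalom $S_{\alpha,f}\in V[G]$ that captures every $x\in\bN^\bN\cap V_\alpha$ with $x\leq f$.
\end{lem}

\begin{proof}
Let $h(k):=N(2^{-k})$, as in Theorem \ref{iterintro}\eqref{B2}. For $F\in\bN^\bN\cap V$, put
\begin{equation*}
I_k:=\{F(k)+1,\dots,F(k)+h(k)\},\qquad R_F(k):=\{z(\alpha+n):n\in I_k\}.
\end{equation*}
We first show that every $x\in V_\alpha$ with $x\leq F$ satisfies $x(k)\in R_F(k)$ for all but finitely many $k$. Take a $\bB_\alpha$-name for $x$ that is forced to be bounded by $F$. Let $g_k\colon T\to\{0,\dots,F(k)\}$ approximate $x(k)$ within $2^{-k}$, as in Lemma \ref{approx}. For $n\in I_k$, the clopen set
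\begin{equation*}
\{y\in T:y(\alpha+n)=g_k(y)\}
\end{equation*}
depends only on the coordinates $\leq\alpha+n$. Its $(\alpha+n)$-sections are singletons, so they have $\theta_{\alpha+n}$-value $1$. By Theorem \ref{iterintro}\eqref{B2}, the complement of the union of these $h(k)$ sets has submeasure at most $2^{-k}$. So the Boolean value of ``$x(k)\notin R_F(k)$'' has submeasure at most $2^{1-k}$, and the Borel--Cantelli lemma applies.

It remains to reduce the width. In $V$, fix a strictly increasing sequence $(n_k)$ with $n_k\geq h(k)$, and a coding of finite sequences by integers. Let $F(k)$ be an upper bound for the codes of all the sequences $x\rest n_{k+1}$ with $x\leq f$. For $n_k\leq n<n_{k+1}$, let $S_{\alpha,f}(n)$ be the set of values $\sigma(n)$, where $\sigma$ is a sequence of length $n_{k+1}$ whose code is in $R_F(k)$. For $n<n_0$, let $S_{\alpha,f}(n)$ be empty. Then $|S_{\alpha,f}(n)|\leq n$. Given $x\in V_\alpha$ with $x\leq f$, apply the previous paragraph to the function that sends $k$ to the code of $x\rest n_{k+1}$.
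\end{proof}

The values of the cardinal invariants now follow from Lemmas \ref{random} and \ref{slalom}.

\begin{proof}[Proof of Theorem \ref{main}]
We work in $V[G]$. Every function in $\bN^\bN$ is bounded by a function in $V$. By the ccc, every infinite set of ground model functions is included in a ground model set of the same size. It follows that $\kb$ and $\kd$ keep their values, and that they are witnessed by families of functions from $V$.

\eqref{m1} We first show that each set $\bC\cap V_\beta$ is null-additive. Let $(I_n)$ be a partition into finite intervals, and choose $\alpha\geq\beta$ such that $(I_n)\in V_\alpha$. For $x\in\bC\cap V_\beta$, consider the function that sends $n$ to the code of $x\rest I_n$. These functions belong to $V_\alpha$, and they are all bounded by one $f\in V$. So $S_{\alpha,f}$ captures them, and Proposition \ref{chars}\eqref{charNA} applies. Consequently $\non(\NA)\geq\kappa$ and $\cov(\NA)\leq\kappa$.

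By Lemma \ref{random}, the set of all the reals $z(\alpha)$ is not null, and fewer than $\kappa$ null sets cannot cover $\bC$. Thus $\non(\sN)\leq\kappa\leq\cov(\sN)$. The inclusions between the four ideals give \eqref{m1}.

\eqref{m2} A family of fewer than $\min\{\kb,\kappa\}$ functions is included in some $V_\alpha$, and is eventually dominated by some $f\in V$. Its members are then captured by $S_{\alpha,f}$, because capturing is unaffected by finite changes. Hence, by Proposition \ref{chars}\eqref{charN},
\begin{equation*}
\min\{\kb,\kappa\}\leq\add(\sN)\leq\add(\sM)\leq\min\{\kb,\non(\sN)\}=\min\{\kb,\kappa\}.
\end{equation*}
Similarly, every function is captured by some $S_{\alpha,f}$, with $f$ in a fixed dominating family of size $\kd$. Hence
\begin{equation*}
\max\{\kd,\kappa\}=\max\{\kd,\cov(\sN)\}\leq\cof(\sM)\leq\cof(\sN)\leq\max\{\kd,\kappa\}.
\end{equation*}

\eqref{m3} Cicho\'n's diagram and \eqref{m1} give $\cov(\sM)\leq\min\{\kd,\kappa\}$ and $\non(\sM)\geq\max\{\kb,\kappa\}$. For the reverse inequalities, let $(J_n)$ be the partition of $\bN$ into consecutive intervals with $|J_n|=n$. For $y\in\bN^\bN$, let $y^*(n)$ be the code of $y\rest J_n$. Since $|S_{\alpha,f}(n)|\leq|J_n|$, there is a function $g_{\alpha,f}$ that, for each $n$, agrees at some point of $J_n$ with every function on $J_n$ whose code is in $S_{\alpha,f}(n)$. Applying Lemma \ref{slalom} to $\min\{y^*,f\}$, we obtain:
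\begin{quote}
if $y\in V_\alpha$, and $y^*(n)\leq f(n)$ for infinitely many $n$, then $g_{\alpha,f}$ is infinitely often equal to $y$.
\end{quote}

Let $Y\subseteq\bN^\bN$ have size less than $\min\{\kd,\kappa\}$. Then $Y\subseteq V_\alpha$ for some $\alpha$. Since $\{y^*:y\in Y\}$ is not dominating, a single $f\in V$ exceeds each of its members infinitely often. So $g_{\alpha,f}$ is infinitely often equal to every member of $Y$. By Proposition \ref{chars}\eqref{charM}, $\cov(\sM)\geq\min\{\kd,\kappa\}$.

Finally, let $f$ range over an unbounded family of size $\kb$. Then every function is infinitely often equal to some $g_{\alpha,f}$. By Proposition \ref{chars}\eqref{charM}, $\non(\sM)\leq\max\{\kb,\kappa\}$.
\end{proof}

\section{Concluding remarks}

Other choices of the ground model give other constellations. By Hechler's theorem (see \cite[Section 2]{blass}), $\kb\leq\kd$ can be given any regular uncountable values. Taking $\kappa$ above both in Theorem \ref{main}, we get the consistency of
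\begin{equation*}
\aleph_1<\add(\sN)=\kb<\cov(\sM)=\kd<\cov(\sN)=\non(\sN)=\non(\sM).
\end{equation*}

The case $\delta=\omega$ of Theorem \ref{iterintro} gives a short proof of Talagrand's theorem that there is a non-zero exhaustive submeasure which dominates no non-zero measure. Take $X_n=\{0,\dots,n\}$, with $\theta_n=1$ on non-empty sets. Given $\eps>0$, let $I$ be a set of $N(\eps)$ integers greater than $N(\eps)/\eps$. For $\tau\in\prod_{n\in I}X_n$, the set of points that differ from $\tau$ at every $n\in I$ has submeasure at most $\eps$. Every point belongs to a proportion at least $1-\eps$ of these sets. So every finitely additive measure $\mu\leq\nu$ satisfies $(1-\eps)\mu(T)\leq\eps$, and therefore $\mu=0$.

The last question of \cite{calderon} also has a positive answer. Let $(A_n)\in V$ be a sequence of open covers of $\bC$ such that every finite set is included in a member of each $A_n$. By compactness of $\bC^n$, there is an $m_n$ such that any $n$ cylinders of length $m_n$ are included in a single member of $A_n$. Apply Lemma \ref{slalom} to the codes of the sequences $x\rest m_n$. This gives sets $U_n\in A_n$ such that every ground model real belongs to all but finitely many $U_n$, and no unbounded real has been added.

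In our models $\non(\NA)=\non(\MA)$. The reason is that $N(\eps)$ does not depend on the sizes of the factors. Separating these two cardinals below $\kb$ would answer the following question from \cite{cmr}, which we leave open.

\begin{quest}[Cardona--Mej\'ia--Rivera-Madrid]
Is it consistent that $\non(\NA)<\non(\MA)<\kb$?
\end{quest}

The factors in Theorem \ref{iterintro} are given in the ground model. This is enough for definable forcing notions, but a forcing axiom would require more.

\begin{quest}
Does Theorem \ref{iterintro} extend to iterations in which $\theta_t$ is a name in the algebra generated by the coordinates below $t$?
\end{quest}

In the known models where the ten independent entries of Cicho\'n's diagram are all different, such as that of \cite{gks}, we have $\non(\sM)<\cov(\sM)$. Preservation theorems for the algebras constructed here might give access to the other order.

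\begin{quest}
Can these ten entries be pairwise different while $\cov(\sM)<\kb$?
\end{quest}

\begin{thebibliography}{99}

\bibitem{bj}
T.~Bartoszy\'nski and H.~Judah, \emph{Set theory: On the structure of the real line}, A K Peters, 1995.

\bibitem{blass}
A.~Blass, \emph{Combinatorial cardinal characteristics of the continuum}, Handbook of set theory, Springer, 2010, 395--489.

\bibitem{brendleproblems}
J.~Brendle, \emph{Some problems in forcing theory: large continuum and generalized cardinal invariants}, RIMS K\^oky\^uroku 2042 (2017).

\bibitem{shattered}
J.~Brendle, \emph{Shattered iterations}, preprint, 2023.

\bibitem{calderon}
D.~Calder\'on, \emph{Borel's conjecture and meager-additive sets}, arXiv preprint, 2020.

\bibitem{cmr}
M.~A. Cardona, D.~A. Mej\'ia, and I.~E. Rivera-Madrid, \emph{Uniformity numbers of the null-additive and meager-additive ideals}, arXiv:2401.15364.

\bibitem{farah}
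I.~Farah, \emph{Examples of $\eps$-exhaustive pathological submeasures}, Fund. Math. 181 (2004), 257--272.

\bibitem{fgks}
A.~Fischer, M.~Goldstern, J.~Kellner, and S.~Shelah, \emph{Creature forcing and five cardinal characteristics in Cicho\'n's diagram}, Arch. Math. Logic 56 (2017), 1045--1103.

\bibitem{fremlin}
D.~H. Fremlin, \emph{Measure theory, Volume 3: Measure algebras}, second edition, Torres Fremlin, 2012.

\bibitem{fremmill}
D.~H. Fremlin and A.~W. Miller, \emph{On some properties of Hurewicz, Menger, and Rothberger}, Fund. Math. 129 (1988), 17--33.

\bibitem{gjs}
M.~Goldstern, H.~Judah, and S.~Shelah, \emph{Strong measure zero sets without Cohen reals}, J. Symbolic Logic 58 (1993), 1323--1341.

\bibitem{gks}
M.~Goldstern, J.~Kellner, and S.~Shelah, \emph{Cicho\'n's maximum}, Ann. of Math. 190 (2019), 113--143.

\bibitem{laver}
R.~Laver, \emph{On the consistency of Borel's conjecture}, Acta Math. 137 (1976), 151--169.

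\bibitem{roberts}
J.~W. Roberts, \emph{Maharam's problem}, Proceedings of the Orlicz Memorial Conference (P.~Kranz and I.~Labuda, eds.), University of Mississippi, 1991.

\bibitem{shelah}
S.~Shelah, \emph{Every null-additive set is meager-additive}, Israel J. Math. 89 (1995), 357--376.

\bibitem{talagrand}
M.~Talagrand, \emph{Maharam's problem}, Ann. of Math. 168 (2008), 981--1009.

\end{thebibliography}

\end{document}
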